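\documentclass{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\B}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}

\title{A Littlewood-Richardson rule for all symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be the fixed subgroup of an involution of a simply connected complex semisimple group $G$. The multiplicity of an irreducible $K$-module in an irreducible $G$-module is the integral of a product of two characters. The symplectic and orthogonal vanishing integrals for Hall-Littlewood and Macdonald polynomials deform special cases of it. Cancellation-free evaluations of this integral have been found for particular families of pairs $(G,K)$. We give one rule that holds for every symmetric pair and all highest weights. The multiplicity counts broken lines in the dominant chamber, running from $\lambda+2\rho$ to $\mu+2\rho_K$, whose segments are labelled by $K$-orbits on the flag variety. The proof attaches to each orbit a family of classes depending on a Hall-Littlewood parameter, computes the action of Hecke operators on these classes, and shows that their leading coefficients obey a wall-crossing formula without signs.
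\end{abstract}

\maketitle

\section{Introduction}

The branching problem asks how an irreducible representation of a group decomposes under a subgroup. Weyl's character formula always gives the multiplicities as alternating sums. What one wants instead is a rule like that of Littlewood and Richardson, in which each multiplicity is the size of an explicit set.

We consider this problem for symmetric pairs. Let $G$ be a simply connected complex semisimple group and $\theta$ an involution of $G$. The fixed group $K=G^{\theta}$ is connected and reductive. Write $V_\lambda$ and $V^K_\mu$ for the irreducible modules of $G$ and $K$, and $\chi_\lambda$ and $\chi^K_\mu$ for their characters. If $K_c$ is a compact form of $K$, then
\begin{equation}\label{integral}
[V_\lambda:V_\mu^K]=\int_{K_c}\chi_\lambda(k)\,\overline{\chi^K_\mu(k)}\,dk .
\end{equation}
The model evaluation of such an integral is the following.

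\begin{theorem}[Littlewood \cite{L}]\label{littlewood}
If $\lambda$ and $\mu$ are partitions with at most $n$ parts, then
\[
\int_{S\in Sp(2n)}s_\lambda(S)\,sp_\mu(S)\,dS=\sum_{\beta'\text{ even}}c^\lambda_{\mu,\beta}.
\]
\end{theorem}

\noindent Rains and Vazirani \cite{RV} lifted the case $\mu=0$, and its orthogonal counterpart, to Macdonald polynomials. Venkateswaran \cite{V} interpreted the Hall-Littlewood version of the symplectic integral, for every $\mu$, as a measure count on a $p$-adic symmetric space. She deduced that, in the range of Theorem \ref{littlewood}, it vanishes exactly when the classical multiplicity does. Her four spaces do not account for the orthogonal group.

Positive rules for (\ref{integral}) have been found one family at a time. The main ones are the following.

\begin{center}
\begin{tabular}{|l|l|}
\hline
Pair & Rules\\
\hline
$G\subset G\times G$, and Levi subgroups & \cite{Li,BZ}\\
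\hline
classical pairs, in a stable range & \cite{L,HTW}\\
\hline
$Sp_{2n}\subset Gl_{2n}$ & \cite{Su,ST}\\
\hline
$O_n\subset Gl_n$, and further classical families & \cite{Kw,JK,W}\\
\hline
\end{tabular}
\end{center}

\noindent For a general pair, Kostant \cite{Ko} describes the multiplicity space by linear equations, and Vogan \cite{Vo} gives an algorithm involving signs. We know of no earlier cancellation-free rule that covers all pairs, or that covers a pair such as $(E_8,D_8)$. Our main result is such a rule.

\begin{theorem}\label{main}
Let $(G,K)$ be any symmetric pair as above, and let $\lambda$ and $\mu$ be dominant weights of $G$ and $K$. Then
\[
\int_{K_c}\chi_\lambda(k)\,\overline{\chi^K_\mu(k)}\,dk
=\#\{\text{paths of weight $\mu$ starting at }((Y_{\mathrm{open}},0),\lambda+2\rho)\}.
\]
\end{theorem}

\noindent Paths are defined in Section \ref{paths}; here is the picture. Each $K$-orbit $Y$ on the flag variety determines an involution $\theta_Y$ of the weight lattice. A path starts on the open orbit at the point $\lambda+2\rho$. While on the orbit $Y$, it moves straight towards its projection on the fixed space of $\theta_Y$. When a coroot takes an integer value, the path may drop to certain smaller orbits, and it then changes direction accordingly. It must stay in the open dominant chamber until its endpoint, which restricts to $\mu+2\rho_K$. The only input is the finite set of orbits, with its involutions and its moves under simple roots, and this is combinatorial data \cite{RS,AdC}. The same rule decomposes a module attached to each orbit closure (Theorem \ref{general}).

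As with Hall polynomials, the multiplicities will come from leading coefficients of polynomials in a parameter $t$. For a strictly dominant weight $\delta$, the Hall-Littlewood polynomial $P_\delta(x;t)$ is the Euler characteristic of $L_\delta\otimes\sum_i(-t)^i\Omega^i$ on the flag variety. We use the analogous class for a single orbit, and we allow $\delta$ to be real. The parameter $t$ makes the Hecke operators invertible, and this is essential in one step of the proof. We claim positivity only for the leading coefficients.

Several ideas are borrowed. The shape of the rule is modelled on Lakshmibai-Seshadri paths \cite{Li} and the alcove model \cite{LP}. Shrinking a continuous parameter to zero while recording what happens at each wall is the strategy of the unitarity algorithm of \cite{ALTV}. Davis and Vilonen \cite{DV} carried it out for Hodge filtrations, and our leading coefficients are modelled on the lowest piece of their filtration. The classes we use are the twisted motivic Chern classes of Koncki and Weber \cite{KW1}, who computed the Hecke action for Schubert cells in \cite{KW2}. Proposition \ref{hecke} is a version of the formulas of Lusztig and Vogan \cite{LV}; see also Davis and Mason-Brown \cite{DM}. Our contributions are the explicit positive wall-crossing formula (Proposition \ref{wall}) and the choice of endpoint, which leaves either one irreducible character or zero (Proposition \ref{ends}).

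Section 2 fixes notation and states the rule. Section 3 proves the three propositions just mentioned. Section 4 combines them and gives examples.

\section{Background}

\subsection{Orbits on the flag variety}\label{orbits}
Let $\B$ be the variety of Borel subgroups of $G$, let $X$ be the weight lattice, and let $C\subset X_\R$ be the open dominant chamber. We write $\xi_\beta=\langle\xi,\beta^\vee\rangle$. At a point $B\in\B$ the positive roots are the weights of $\mathfrak g/\mathfrak b$, and $L_\xi$ is the line bundle whose fibre at $B$ is the character $\xi$. Thus $H^0(\B,L_\lambda)=V_\lambda$ and $\omega_\B=L_{-2\rho}$. We use the same conventions for $K$.

The following facts are standard \cite{RS,LV}. The group $K$ has finitely many orbits on $\B$. A point $B$ of an orbit $Y$ contains a $\theta$-stable maximal torus $T$, and this gives an involution $\theta_Y$ of $X$. The involutions of two orbits differ by an element of the Weyl group, and $\dim Y$ depends only on $\theta_Y$. The stabilizer $K\cap B$ is an extension of $T^\theta$ by a unipotent group. A root $\beta$ is \emph{imaginary} if $\theta_Y\beta=\beta$, \emph{real} if $\theta_Y\beta=-\beta$, and \emph{complex} otherwise.

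Let $\alpha$ be a simple root with reflection $s$, and let $\pi=\pi_\alpha$ be the corresponding $\PP^1$-fibration of $\B$. Its relative tangent bundle is $L_\alpha$. Let $\ell$ be a fibre meeting $Y$. There are five possibilities.
\begin{itemize}
\item \emph{Complex ascent:} $\alpha$ is complex and $\theta_Y\alpha>0$. Then $Y\cap\ell$ is a point, and the rest of $\ell$ lies in an orbit $sY$ with involution $s\theta_Ys$.
\item \emph{Complex descent:} $\alpha$ is complex and $\theta_Y\alpha<0$. Then $\ell\setminus Y$ is a point, lying in an orbit $sY$ with involution $s\theta_Ys$.
\item \emph{Real:} $\ell\setminus Y$ consists of two \emph{special} points. They sweep out a set $Y_\alpha$ consisting of one or two orbits, with involution $s\theta_Y$.
\item \emph{Noncompact:} $\alpha$ is imaginary, a dense part of $\ell$ lies in an orbit $Y^\alpha$ for which $\alpha$ is real, and $Y\cap\ell$ consists of one or both special points.
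\item \emph{Compact:} $\alpha$ is imaginary and $\ell\subset Y$.
\end{itemize}
In the real case we use a coordinate $z$ on $\ell$ for which the special points are $0$ and $\infty$. The root subgroup $Sl_2$ of $\alpha$ meets $K$ in the torus that rescales $z$.

Suppose that $Y$ has no complex descent, and let $\Sigma$ be its set of real simple roots. Every other simple root is sent by $\theta_Y$ to a positive root outside the span of $\Sigma$. Hence $\theta_Y$ permutes the positive roots outside this span, and the real roots are those inside it. So the parabolic subgroup $P_\Sigma\supset B$ is $\theta$-stable, and $\overline Y$ is the full preimage of a closed $K$-orbit in $G/P_\Sigma$.

For any orbit $Y$, put
\[
A_Y=\{\eta\in X_\R:\theta_Y\eta=-\eta\},\qquad \Gamma_Y=(1-\theta_Y)X .
\]
The lattice $\Gamma_Y$ spans $A_Y$ and consists of the characters that are trivial on $T^\theta$. So $L_\kappa|_Y$ has a nonzero invariant section $\sigma_\kappa$ exactly when $\kappa\in\Gamma_Y$. This section is unique up to a scalar.

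\subsection{Paths}\label{paths}
A \emph{label} is a pair $x=(Y,\eta)$ with $\eta\in A_Y/\Gamma_Y$. A \emph{state} is a pair $p=(x,\delta)$ with $\delta\in\eta+X$, and it is \emph{dominant} if $\delta\in C$. For $u\in A_Y$ we set $p+u=((Y,\eta+u),\delta+u)$.

A root $\beta$ is \emph{integral} for $x$ if $\eta_\beta\in\Z$. Imaginary roots are always integral. If $\beta$ is real, then $\eta_\beta$ is well defined modulo $2$. A \emph{wall} is a hyperplane of $p+A_Y$ on which some non-imaginary root is integral. The walls divide $p+A_Y$ into relatively open \emph{faces}.

For a simple root $\alpha$ that is not imaginary, define the involution
\[
s\times(Y,\eta)=\begin{cases}(sY,s\eta),&\alpha\text{ complex},\\ (Y,s\eta+\alpha),&\alpha\text{ real}.\end{cases}
\]
If $\alpha$ is not integral, this move has a \emph{cost} $c_\alpha(x)$. The cost is $0$ if $\alpha$ is a complex ascent, or if $\alpha$ is real and $\lfloor\eta_\alpha\rfloor$ is even. Otherwise the cost is $1$.

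\begin{definition}
The additive operator $U_\alpha$ on formal sums of labels is defined as follows. If $\alpha$ is not integral for $x$, then $U_\alpha x=s\times x$ when $c_\alpha(x)=0$, and $U_\alpha x=0$ when $c_\alpha(x)=1$. If $\alpha$ is integral, then
\[
U_\alpha x=\begin{cases}
x+s\times x,&\alpha\text{ a complex ascent},\\
x+x^\alpha,&\alpha\text{ noncompact},\\
x,&\alpha\text{ real and $\eta_\alpha$ odd},\\
0,&\text{otherwise}.
\end{cases}
\]
Here $x^\alpha$ is the sum of the distinct labels among $(Y^\alpha,\eta)$ and $(Y^\alpha,\eta+\alpha)$.
\end{definition}

\begin{definition}\label{defJ}
Let $x=(Y,\eta)$ lie on at most one wall. We define a sum of labels $J(x)$ by induction on $\dim Y$.
\begin{enumerate}
\item[(J1)] If $Y$ has a complex descent, choose one, say $\alpha$, and put $J(x)=U_\alpha J(s\times x)$.
\item[(J2)] Suppose $Y$ has no complex descent. If no real root is integral, put $J(x)=x$. Otherwise exactly one positive real root $\beta$ is integral. Choose reflections $s_1,\dots,s_k$ in real simple roots which, applied in this order, lower the height of $\beta$ until it becomes a simple root $\alpha$. Put
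\[
x_0=s_k\times\cdots\times s_1\times x=(Y,\eta_0);
\]
each of these moves is through a non-integral root. If $(\eta_0)_\alpha$ is odd, put $J(x)=x$. If it is even, choose the representative $\eta_0$ so that $(\eta_0)_\alpha=0$, and form the label $x'=(Y',\eta_0)$ for each orbit $Y'\subset Y_\alpha$. Apply the moves $s_k,\dots,s_1$ to $x_0$ and to each $x'$, adding up the costs. Then $J(x)$ is $x$ plus the images of those $x'$ whose total cost equals that of $x_0$.
\end{enumerate}
\end{definition}

Thus $J(x)$ is $x$ plus a sum of labels on orbits of smaller dimension. For (J1) this holds because $U_\alpha$ raises dimensions by at most one. For (J2), the new orbits lie in $\overline Y$, and their involutions have smaller $(-1)$-eigenspace than $\theta_Y$. We call the terms of $J(x)-x$, counted with multiplicity, the \emph{drops} of $x$.

Now let $p=((Y,\eta),\delta)$ be a dominant state. We first put it in general position. Choose $v\in C$ and $\epsilon>0$, let $p_*=p-\epsilon(1-\theta_Y)v$, and let $\delta_*$ be the weight component of $p_*$. Put
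\[
u=\tfrac12(1-\theta_Y)\delta_*,\qquad p^+=p_*-u .
\]
We require that the segment $(p,p_*]$ be dominant and meet no wall, and that no point of $[p_*,p^+)$ lie on two walls. A general choice with $\epsilon$ small has these properties. The \emph{track} of $p$ is the set of dominant states $p^++\tau u$ with $0<\tau\le1$. The \emph{endpoint} of $p$ is $p^+$; its weight component is $\frac12(1+\theta_Y)\delta$. We fix all choices, here and in Definition \ref{defJ}, in any way.

A state $((Y,\eta),\delta)$ is \emph{final} if $\theta_Y\delta=\delta$, if $\delta\in\overline C$, and if the simple roots $\alpha$ with $\delta_\alpha=0$ are real, are pairwise orthogonal, and have $\eta_\alpha$ even. For a final state, take $B\in Y$ and let $P\supset B$ be the parabolic subgroup given by these simple roots. Then $P$ is $\theta$-stable, $K\cap P$ is a Borel subgroup of $K$, and $\delta$ is a rational character of $P$. The \emph{weight} of the final state is $\delta|_{K\cap P}-2\rho_K$.

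\begin{definition}
A \textbf{path of weight $\mu$} starting at $p_0$ is a sequence of dominant states $p_0,\dots,p_r$, with $r\ge0$, such that:
\begin{enumerate}
\item for $i<r$, we have $p_{i+1}=(x',\delta)$, where $(x,\delta)$ is a point of the track of $p_i$ lying on a wall and $x'$ is one of the drops of $x$;
\item the endpoint of $p_r$ is final of weight $\mu$.
\end{enumerate}
The choice of drop is part of the path, so a repeated drop gives several paths.
\end{definition}

Each track meets finitely many walls, and each drop lowers the dimension of the orbit. So there are finitely many paths starting at $p_0$.

\subsection{Twisted motivic Chern classes}
Let $\cK$ be the Grothendieck group of coherent sheaves on $\B$ that are equivariant for a maximal torus of $K$. The Euler characteristic $\chi$ maps $\cK$ to the character ring of this torus.

Let $f:Z\to\B$ be an equivariant map from a smooth quasi-projective $K$-variety. A \emph{twist} on $Z$ is a formal product $\sigma=\prod\sigma_i^{a_i}$, where $a_i\in\R$ and $\sigma_i$ is a nowhere vanishing invariant section of some $f^*L_{\xi_i}$. A \emph{good compactification} is a smooth projective $K$-variety $\widetilde Z\supset Z$ to which $f$ extends, with simple normal crossing boundary $D$. On it, $\dv\sigma=\sum a_i\dv\sigma_i$ is a real divisor supported on $D$. Define
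\[
[Z,\sigma]=\sum_{i}(-t)^i\,f_*\Big(\Omega^i_{\widetilde Z}(\log D)\big(\lceil\dv\sigma\rceil-D\big)\Big)\in\cK[t].
\]
Koncki and Weber \cite{KW1} prove that this class does not depend on the good compactification. (They use rational exponents. Real exponents can be replaced by rational ones without changing the roundings on finitely many given compactifications.) The class has degree at most $\dim Z$, and the coefficient of $(-t)^{\dim Z}$ is $f_*\big(\omega_{\widetilde Z}(\lceil\dv\sigma\rceil)\big)$.

\begin{lemma}\label{motivic}
\hfill
\begin{enumerate}
\item If $Z_1\subset Z$ is a smooth closed invariant divisor, then $[Z,\sigma]=[Z\setminus Z_1,\sigma]+[Z_1,\sigma]$.
\item Let $\phi$ be a nowhere vanishing invariant section of $f^*L_{2\xi}$, and let $Z'=\{y\in f^*L_\xi:y^2=\phi\}$. Then $[Z',\sigma]=[Z,\sigma]+L_{-\xi}\,[Z,\sigma\phi^{1/2}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
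(1) Choose $\widetilde Z$ so that $D$ and the closure $\widetilde Z_1$ together have simple normal crossings. Then twist the exact sequence
\[
0\to\Omega^i(\log(D+\widetilde Z_1))(-\widetilde Z_1)\to\Omega^i(\log D)\to\Omega^i_{\widetilde Z_1}(\log D|_{\widetilde Z_1})\to0 .
\]

(2) After blowing up intersections, the components of $D$ along which $\phi$ has odd order are disjoint. The normalization of $\widetilde Z$ in $Z'$ is then a good compactification, and its logarithmic forms are pulled back from $\widetilde Z$. A function $h$, regular off the boundary, is a local section of $\cO(\lceil\dv\sigma\rceil-D)$ exactly when $h\sigma$ has positive order along each boundary component. On the cover, write $h=h_0+h_1y$, where $h_1$ is a section of $f^*L_{-\xi}$. The condition says that $h_0\sigma$ and $h_1\sigma\phi^{1/2}$ both have positive orders. This gives the two terms.
\end{proof}

Writing $\eta\in A_Y$ in a basis of $\Gamma_Y$ gives a twist $\sigma_\eta$ on $Y$, whose divisor is linear in $\eta$. For a state $p=((Y,\eta),\delta)$ we define
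\[
m(p)=(-t)^{-\dim Y}\,L_{\delta-\eta}\,[Y,\sigma_\eta]\in\cK[t^{-1}].
\]
This does not depend on the representative $\eta$, because $\cO(\dv\sigma_\kappa)\cong f^*L_\kappa$ for $\kappa\in\Gamma_Y$. The constant term of $m(p)$ is
\begin{equation}\label{defe}
e(p)=L_{\delta-\eta}\,f_*\big(\omega_{\widetilde Y}(\lceil\dv\sigma_\eta\rceil)\big).
\end{equation}
We extend $e(x,\delta)$ additively to sums of labels $x$.

\section{Main Results}

In this section we determine how $e(p)$ changes along a track, and what remains at the end. We begin with the boundary equations of Beilinson and Bernstein \cite[\S3.5]{BB}.

\begin{lemma}\label{boundary}
Let $v\in\overline C$, and let $D_i$ be a boundary component of a good compactification of $Y$, with image $\overline{Y'}$ in $\B$. The order of $\sigma_{(1-\theta_Y)v}$ along $D_i$ is nonnegative, and it is positive unless $\theta_{Y'}v=\theta_Yv$. In particular, it is positive if $v\in C$.
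\end{lemma}

\begin{proof}
By linearity, it suffices to prove the first two claims for a fundamental weight $v$. The map $B\mapsto(B,\theta B)$ sends $Y$ into a single $G$-orbit in $\B\times\B$. The closure of this orbit is a family of Schubert varieties over the second factor. The extremal weight vector of $V_v$ belonging to the open cell gives an invariant section of a line bundle on this closure. It is nonzero exactly on the cells with the same extremal weight. Its pullback is an invariant section of $L_{v-\theta_Yv}$ on $\overline Y$, which is nonzero exactly on the orbits $Y'$ with $\theta_{Y'}v=\theta_Yv$.

If $v\in C$, this equality forces $\theta_{Y'}=\theta_Y$. Then $\dim Y'=\dim Y$, which is impossible for a boundary orbit.
\end{proof}

Next we introduce the Hecke operators. Fix a simple root $\alpha$. Let $\mathcal D$ be the variety of pairs of points in the same fibre of $\pi=\pi_\alpha$, with diagonal $\Delta$. We have $\cO(\Delta)|_\Delta=L_\alpha$ and
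\begin{equation}\label{swap}
\pr_1^*L_\xi(-\xi_\alpha\Delta)\cong\pr_2^*L_{s\xi}.
\end{equation}
Indeed, the left side is trivial on the fibres of $\pr_2$ and restricts to $L_{s\xi}$ on $\Delta$. For $k\in\Z$, define an operator on $\cK[t^{-1}]$ by
\[
T_kF=\pr_{2*}\Big(\pr_1^*F\otimes\big(\pr_2^*L_{-\alpha}-t^{-1}\cO(-\Delta)\big)(-k\Delta)\Big),
\]
and let $\overline T_k$ be its constant term. From (\ref{swap}) and restriction to $\Delta$ we get
\begin{equation}\label{Trel}
T_{k+\xi_\alpha}L_\xi=L_{s\xi}T_k,\qquad T_{k-1}=T_k+(1-t^{-1})L_{-k\alpha}.
\end{equation}
Also $T_0=R+t^{-1}$ and $T_{-1}=R+1$, where $R=(L_{-\alpha}-t^{-1})\pi^*\pi_*$. Since $\pi_*L_{-\alpha}=-1$, we have $R^2=-(1+t^{-1})R$. It follows that
\begin{equation}\label{quad}
T_{-k-1}T_k=t^{-1},\qquad \overline T_0^{\,2}=-\overline T_0,\qquad \pi_*\overline T_{-1}=0 .
\end{equation}

\begin{proposition}\label{hecke}
Let $(x,\delta)$ be a state, let $\alpha$ be a simple root, and put $k=\lfloor\delta_\alpha\rfloor$.
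\begin{enumerate}
\item If $\alpha$ is a complex ascent, then $T_k\,m(x,\delta)=m(s\times x,s\delta)$.
\item If $\alpha$ is not integral, then $T_k\,m(x,\delta)=t^{-c_\alpha(x)}\,m(s\times x,s\delta)$.
\item In all cases, $\overline T_{\lceil\delta_\alpha\rceil-1}\,e(x,\delta)=e(U_\alpha x,s\delta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\alpha$ is not integral, (3) follows from (2). If $\alpha$ is integral, then by (\ref{Trel}) statement (3) is equivalent to
\begin{equation}\label{integralcase}
\overline T_k\,e(x,\delta)=e(U_\alpha x,s\delta)-e(x,s\delta).
\end{equation}
By (\ref{Trel}) again, none of the statements changes when $\delta$ is translated by an element of $X$. Unless we say otherwise, we take $\delta=\eta$, where $x=(Y,\eta)$. Put $a=\eta_\alpha$.

Let $Z=\{(B,B')\in\mathcal D\setminus\Delta:B\in Y\}$, mapping to $\B$ by $\pr_2$. By (\ref{swap}), $\sigma_\eta$ gives a twist $\sigma'$ on $Z$. The $\PP^1$-bundle $\widetilde Y\times_\B\mathcal D$ is a good compactification of $Z$, and on it $\dv\sigma'$ is the pullback of $\dv\sigma_\eta$ minus $a\Delta$. Since $\lceil-a\rceil=-k$, we obtain
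\begin{equation}\label{Z}
T_k\,m(x,\eta)=(-t)^{-\dim Y-1}\,[Z,\sigma'].
\end{equation}

\textbf{Case 1: complex ascent.} The map $\pr_2$ identifies $Z$ with $sY$, and $\sigma'$ with $\sigma_{s\eta}$. This proves (1), and hence (2) and (\ref{integralcase}) in this case.

\textbf{Case 2: complex descent.} If $a\notin\Z$, then Case 1 gives $m(x,\delta)=T_{-k-1}m(s\times x,s\delta)$, and (2) follows from (\ref{quad}). If $a\in\Z$, translate so that $\delta_\alpha=0$. Then $e(x,\delta)$ is in the image of $\overline T_0$, so $\overline T_0$ acts on it by $-1$. This is (\ref{integralcase}).

\textbf{Case 3: compact.} Here $a=0$, and both $Y$ and $\sigma_\eta$ are pulled back from $\pi(Y)$. So $e(x,\eta)$ has the form $L_{-\alpha}\pi^*F$, and again $\overline T_0$ acts by $-1$.

\textbf{Case 4: noncompact.} Here $a=0$. By Lemma \ref{motivic}(1), the constant term of (\ref{Z}) is unchanged if we replace $Z$ by its part $Z'$ over $Y^\alpha$. On $Z'$ the twist is $\sigma_\eta$, since invariant sections on an orbit are unique up to scalars. Choosing one special point of a fibre is the same as choosing a sign for the vector field $\pm z\partial_z$, whose square is $\sigma_{2\alpha}$.

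If $Y$ contains one special point of each fibre that it meets, then $Z'\cong Y^\alpha$ and $\alpha\in\Gamma_{Y^\alpha}$. If $Y$ contains both, then $Z'$ is the connected double cover of $Y^\alpha$ defined by $\sigma_{2\alpha}$, and $\alpha\notin\Gamma_{Y^\alpha}$. Using Lemma \ref{motivic}(2) in the second situation, we find in both that the constant term is $e(x^\alpha,\eta)$.

\textbf{Case 5: real.} Let $[y_0:y_1]$ be homogeneous coordinates on a fibre, with $z=y_0/y_1$. Invariance under the torus that rescales $z$ shows that $\sigma_\eta$ restricts to $(y_0y_1)^{a/2}$. So $\sigma'$ restricts to
\[
(y_0y_1)^{a/2}\,(y_0y_1'-y_1y_0')^{-a}.
\]

Let $Z_1\subset Z$ be the divisor where $B'$ is special. It is the complement of the zero section in $L_\alpha|_{Y_\alpha}$. We compactify it as $\PP(\cO\oplus L_\alpha)$ over a good compactification of $Y_\alpha$. The twist has orders $-a/2$ and $a/2$ along the two boundary sections. If $a\notin2\Z$, then $\cO(\lceil\dv\sigma'\rceil-D)$ has degree $-1$ on the fibres, while the bundles of logarithmic forms are trivial on them. So $[Z_1,\sigma']=0$ in that case. For any $a$, the class $[Z_1,\sigma']$ has degree at most $\dim Y$, so it does not affect the constant term of (\ref{Z}).

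On $Z\setminus Z_1$, the ratio $w=z(B)/z(B')$ is defined up to inversion. Hence $g=w/(1-w)^2$ is a well defined invariant function, and the formula above gives $\sigma'=\sigma_{s\eta}(B')\,g^{a/2}$. The map $(B',g)$ makes $Z\setminus Z_1$ a double cover of $Y\times\C^*$, branched at $g=-\frac14$. This cover adjoins the square root $\frac{1+w}{1-w}\,z\partial_z$ of $(1+4g)\sigma_{2\alpha}$. Both parts of Lemma \ref{motivic} now give
\[
[Z\setminus Z_1,\sigma']=\gamma_0\,[Y,\sigma_{s\eta}]+\gamma_1\,L_{-\alpha}[Y,\sigma_{s\eta+\alpha}].
\]
Here $\gamma_0$ is the class, pushed forward to a point, of $\C^*$ with twist $g^{a/2}$. Likewise $\gamma_1$ is that of $\C^*\setminus\{-\frac14\}$ with twist $g^{a/2}(1+4g)^{1/2}$. Put $n=\lceil a/2\rceil+1+\lceil-(a+1)/2\rceil$. Riemann-Roch on $\PP^1$ gives
\begin{align*}
\gamma_0&=(1-t)\big(\lceil a/2\rceil+\lceil-a/2\rceil-1\big)=\begin{cases}t-1,&a\in2\Z,\\0,&\text{otherwise},\end{cases}\\
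\gamma_1&=(n-2)-t(n-1)=\begin{cases}-t,&a\in(0,1)+2\Z,\\-1,&\text{otherwise}.\end{cases}
\end{align*}
For $a\notin\Z$, this is (2). For $a$ odd, the constant term of (\ref{Z}) is $0$. For $a$ even it is $-e(x,s\eta)$, because then $s\eta-\eta\in2\Z\alpha\subset\Gamma_Y$. Both values agree with (\ref{integralcase}).
\end{proof}

We come to the wall-crossing formula. Call $u\in A_Y$ \emph{positive} if $u_\beta>0$ for every root $\beta>0$ with $\theta_Y\beta<0$. For example, $(1-\theta_Y)v$ is positive for $v\in C$.

\begin{proposition}\label{wall}
The function $e$ is constant on each face. If $p=(x,\delta)$ lies on at most one wall and $u$ is positive, then for small $\epsilon>0$,
\begin{equation}\label{cross}
e(p-\epsilon u)=e(p),\qquad e(p+\epsilon u)=e(J(x),\delta).
\end{equation}
\end{proposition}

\begin{proof}
Write $x=(Y,\eta)$. We first prove (\ref{cross}) when $\eta$ is a \emph{very general} point of some rational affine hyperplane $H\subset A_Y$, meaning that it lies on no other rational hyperplane. We do not assume that $H$ is a wall. A rational linear function that is not constant on $H$ is then not an integer at $\eta$. We use induction on $\dim Y$.

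\textbf{Case 1: $Y$ has a complex descent.} Let $\alpha$ be the descent chosen in (J1), and put $p_0=(s\times x,s\delta)$. The vector $su$ is positive for $sY$, so (\ref{cross}) holds for $p_0$ and $su$. By Proposition \ref{hecke}(1),
\[
e(p+\tau u)=\overline T_{\lfloor-\delta_\alpha-\tau u_\alpha\rfloor}\,e(p_0+\tau su)\qquad(\tau\in\R).
\]
Since $u_\alpha>0$, the subscript is the same for $\tau=-\epsilon$ as for $\tau=0$. This gives the first equation. For $\tau=\epsilon$ the subscript is $\lceil(s\delta)_\alpha\rceil-1$. Proposition \ref{hecke}(3) then gives $e(p+\epsilon u)=e(U_\alpha J(s\times x),\delta)$.

In the remaining cases $Y$ has no complex descent. Let $\Sigma$ be its set of real simple roots. We now work with $m$ rather than $e$. By Proposition \ref{hecke}(2), an identity among the classes $m$ can be carried through a move $s\times$ in a non-integral root, at the price of powers of $t$. The operator and the cost are the same at $p\pm\epsilon u$ as at $p$.

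\textbf{Case 2: no real coroot is constant on $H$.} Choose $\zeta$ parallel to $H$ with $\zeta_\beta\neq0$ for all real roots $\beta$. No real root is integral, so after moves in $\Sigma$ we may assume that $\zeta_\alpha>0$ for all $\alpha\in\Sigma$. The sum $\xi$ of the positive roots that are not real is fixed by $\theta_Y$. It is orthogonal to $\Sigma$ and positive on the other simple coroots. So $v=\zeta/2+N\xi$ lies in $C$ for large $N$, and $\zeta=(1-\theta_Y)v$.

By Lemma \ref{boundary}, no coefficient of $\dv\sigma_\eta$ is constant on $H$. Hence none is an integer, and $m$ is constant near $p$. This agrees with $J(x)=x$.

\textbf{Case 3: the coroot of a positive real root $\beta$ is constant on $H$.} Suppose first that $\beta=\alpha$ is simple. In this step we use only that $u_\alpha>0$. The set $Y\cup Y_\alpha=\pi^{-1}\pi(Y)$ is smooth and open in $\overline Y$. Choose a good compactification $\widetilde Y$ which is an isomorphism over this set, and in which the closure $D_0$ of $Y_\alpha$ is smooth. The order of $\sigma_\eta$ along $D_0$ is $\eta_\alpha/2$.

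We claim that no other coefficient of $\dv\sigma_\eta$ is an integer. Let $v$ be the sum of the fundamental weights other than that of $\alpha$. Then $(1-\theta_Y)v$ is parallel to $H$. By Lemma \ref{boundary}, it suffices to show that a boundary orbit $Y'$ with $\theta_{Y'}v=\theta_Yv$ lies in $Y_\alpha$.

Such an orbit has $\theta_{Y'}=s\theta_Y$, so it has codimension one in $\overline Y$. Recall that $\overline Y$ is the preimage of a single orbit in $G/P_\Sigma$. Hence for some $\alpha'\in\Sigma$ the set $\overline{Y'}$ is not a union of fibres of $\pi_{\alpha'}$. By dimension, $\pi_{\alpha'}^{-1}\pi_{\alpha'}(Y')$ then contains $Y$. So $Y'\subset Y_{\alpha'}$, and comparing involutions gives $\alpha'=\alpha$. This proves the claim.

It follows that $m(p-\epsilon u)=m(p)$. It also follows that $m(p+\epsilon u)=m(p)$ unless $\eta_\alpha$ is an even integer. If it is, choose the representative with $\eta_\alpha=0$. Passing to $p+\epsilon u$ then adds $D_0$ to $\lceil\dv\sigma_\eta\rceil$. The restriction of $\Omega^1(\log D)$ to $D_0$ is an extension of $\cO$ by the logarithmic cotangent bundle of $D_0$. The twist $\sigma_\eta$ restricts to the twist $\sigma_\eta$ of $Y_\alpha$. Therefore
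\begin{equation}\label{simplewall}
m(p+\epsilon u)-m(p)=(1-t^{-1})\sum_{Y'\subset Y_\alpha}m((Y',\eta),\delta).
\end{equation}

Now let $\beta$ be arbitrary. Apply moves $s_1,\dots,s_k$ as in (J2) to make it simple. The image of $u$ is positive on the image of $\beta^\vee$, so the preceding paragraphs apply to $x_0$. We carry their conclusions back by Proposition \ref{hecke}(2). This gives $m(p-\epsilon u)=m(p)$. It gives $m(p+\epsilon u)=m(p)$ unless $(\eta_0)_\alpha$ is an even integer, and in that case (\ref{simplewall}) becomes
\[
m(p+\epsilon u)-m(p)=(1-t^{-1})\sum_{x'}t^{\,c(x_0)-c(x')}\,m(s_1\times\cdots\times s_k\times x',\delta),
\]
where $c$ denotes total cost.

The left side lies in $\cK[t^{-1}]$. Each class $e$ is supported on an orbit closure and has generic rank one there, so its Hilbert polynomial has positive leading coefficient. Hence a nonempty sum of such classes is nonzero, and no exponent $c(x_0)-c(x')$ can be positive. Taking constant terms gives (\ref{cross}). This completes the induction.

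\textbf{Passage to arbitrary points.} By (\ref{defe}), $e$ is locally constant outside a locally finite union of rational hyperplanes. A general segment inside an open face crosses these hyperplanes at very general points. At such points no non-imaginary root is integral, so $J(x)=x$ and $e$ does not change. Thus $e$ takes a single value at the general points of each open face.

Let $p$ and $p'$ lie in the same face, and let $u'=(1-\theta_Y)v$ for a general $v\in C$. By Lemma \ref{boundary}, $e(p)=e(p-\epsilon u')$ and $e(p')=e(p'-\epsilon u')$ for small $\epsilon$. These two new states are general points of the same open face. So $e(p)=e(p')$, and $e$ is constant on faces.

Finally, let $p$ move within a face of codimension one. No coroot crosses, reaches or leaves an integer value. So every label in the construction of $J(x)$ moves within a face of its own, and all parities and costs are unchanged. Both sides of each equation in (\ref{cross}) are therefore constant on the face. Since the equations hold at its very general points, they hold at all of its points.
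\end{proof}

It remains to evaluate what is left after the last wall.

\begin{proposition}\label{ends}
Let $p$ be a dominant state, and let $q$ be a point of its track beyond all the walls that the track meets. If $p^+$ is final and its weight $\mu$ is dominant, then $\chi(e(q))=\chi^K_\mu$. Otherwise $\chi(e(q))=0$.
\end{proposition}

\begin{proof}
Write $p^+=((Y,\eta),\delta)$, so that the track consists of the dominant states $p^++\tau u$. Here $\theta_Y\delta=\delta$, and $\delta$ and $\eta$ are rational. By Proposition \ref{wall}, we may move $q$ as near to the end of the track as we wish.

\textbf{Case 1: $\delta\notin\overline C$.} The track ends at a weight $\delta'=\delta+\tau u\in\overline C$ with $\tau>0$. There is a simple root $\alpha$ with $\delta'_\alpha=0$ and $u_\alpha>0$. We have $(\theta_Y\delta')_\alpha=-2\tau u_\alpha<0$. So $\theta_Y\alpha$ is negative and differs from $-\alpha$; that is, $\alpha$ is a complex descent.

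Near the end of the track, the weight component of $q$ pairs with $\alpha^\vee$ to a number in $(0,1)$. By Proposition \ref{hecke}(1), $e(q)$ is then in the image of $\overline T_{-1}$. So $\chi(e(q))=0$ by (\ref{quad}).

\textbf{Case 2: $\delta\in\overline C$.} Take $q=p^++\tau u$ with $\tau$ small. By Lemma \ref{boundary}, $\lceil\dv\sigma_{\eta+\tau u}\rceil=\lfloor\dv\sigma_\eta\rfloor+D$. Hence
\[
e(q)=f_*\big(\omega_{\widetilde Y}(D)\otimes\cL\big),\qquad\text{where }\cL=f^*L_{\delta-\eta}(\lfloor\dv\sigma_\eta\rfloor).
\]
We may perturb $\tau u$ to be rational. Numerically, $\cL(D)$ is then the nef and big class $f^*L_{\delta+\tau u}$ plus a divisor supported on $D$ with coefficients in $[0,1)$. By the Kawamata-Viehweg theorem \cite[Theorem 9.1.18]{La}, $\omega_{\widetilde Y}(D)\otimes\cL$ has no higher cohomology. So $\chi(e(q))$ is the character of
\[
M=H^0\big(\widetilde Y,\omega_{\widetilde Y}(D)\otimes\cL\big).
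\]

Let $B\in Y$, and let $P\supset B$ be the parabolic subgroup whose Levi factor $L\supset T$ has the roots orthogonal to $\delta$. Both $P$ and $L$ are $\theta$-stable. So $K\cap P$ is parabolic in $K$, with connected Levi factor $K\cap L$. The variety $\widetilde Y$ is a homogeneous bundle over $K/(K\cap P)$. Its fibre $F$ is smooth and connected, with normal crossing boundary $D_F$, and $F\setminus D_F$ is a single orbit of $K\cap L$.

Suppose $M\neq0$. We claim that the Lie algebra $\mathfrak k\cap\mathfrak l$ is abelian. For sufficiently divisible $N$, the bundle $f^*L_{N\delta}$ is trivial on $F$, so $\cL^{-N}|_F$ has a nonzero section. As $\omega_F(D_F)\otimes\cL|_F$ has a nonzero section, so does $\omega_F(D_F)^N$.

Choose $\dim F$ vector fields from $\mathfrak k\cap\mathfrak l$ that are independent at some point. Their wedge product is a nonzero section of $\omega_F(D_F)^{-1}$, and by the last paragraph it vanishes nowhere. So these fields trivialize the logarithmic tangent bundle. Global logarithmic $1$-forms on $F$ are closed \cite[3.2.14]{D}, and it follows that all global logarithmic vector fields commute. Thus the derived algebra of $\mathfrak k\cap\mathfrak l$ acts trivially on $F$. It is semisimple and lies in $\mathfrak b$, so it is zero. This proves the claim.

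No root of $L$ is imaginary, since an imaginary coroot is constant and nonzero along the track. No root $\beta$ of $L$ is complex, since a root vector $E_\beta$ would then give a nonzero nilpotent element $E_\beta+\theta E_\beta$ of the toral algebra $\mathfrak k\cap\mathfrak l$. So the simple roots of $L$ are real. They are pairwise orthogonal, because the elements $E_\alpha+\theta E_\alpha$ commute.

We have shown that $M=0$ unless the simple roots $\alpha$ with $\delta_\alpha=0$ are real and pairwise orthogonal. Suppose that they are. Then $\overline Y$ is a bundle over the flag variety $K/(K\cap P)$, and its fibre is a product of lines, one for each such $\alpha$. We may take $\widetilde Y=\overline Y$.

Each $\eta_\alpha$ is an integer, and $\cL$ has degree $2\lfloor\eta_\alpha/2\rfloor-\eta_\alpha$ on the line of $\alpha$. So $M=0$ if some $\eta_\alpha$ is odd. Otherwise $p^+$ is final. In that case $\cL^N\cong f^*L_{N\delta}$, so $\cL$ is pulled back from the line bundle of weight $\delta|_{K\cap P}$. The connected group $K\cap P$ fixes the form $\bigwedge dz/z$ on the fibre, so $\omega_{\widetilde Y}(D)$ is pulled back from the canonical bundle of the base. By the Borel-Weil theorem, $M=V^K_\mu$ if $\mu=\delta|_{K\cap P}-2\rho_K$ is dominant, and $M=0$ if it is not.
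\end{proof}

\section{Generalized integral identity}

The results of the last section apply to any dominant state, and so they give more than Theorem \ref{main}.

\begin{theorem}\label{general}
For a dominant state $p$ and a dominant weight $\mu$ of $K$, let $N(p,\mu)$ be the number of paths of weight $\mu$ starting at $p$. Then
\[
\chi(e(p))=\sum_\mu N(p,\mu)\,\chi^K_\mu,\qquad\text{that is,}\qquad
\int_{K_c}\chi(e(p))\,\overline{\chi^K_\mu}\,dk=N(p,\mu).
\]
In particular, $N(p,\mu)$ does not depend on the choices made in Section \ref{paths}.
\end{theorem}

\begin{proof}
We use induction on the dimension of the orbit $Y$ of $p$. By Lemma \ref{boundary} and the constancy of $e$ on faces, $e(p)=e(p_*)$.

The track leaves $p_*$ in the direction $-u$, where $u=\frac12(1-\theta_Y)\delta_*$ is positive. Let $(x_1,\delta_1),\dots,(x_n,\delta_n)$ be its points on walls, and let $q$ be a point of the track beyond them. Applying Proposition \ref{wall} at each of these points gives
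\[
e(p)=e(q)+\sum_{i=1}^n\ \sum_{x'\text{ a drop of }x_i}e(x',\delta_i).
\]
Now take Euler characteristics. By Proposition \ref{ends}, the first term accounts for the path with $r=0$, if there is one of dominant weight. Each $(x',\delta_i)$ is a dominant state on an orbit of smaller dimension. By induction, its term accounts for the paths that begin with this drop.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $p=((Y_{\mathrm{open}},0),\lambda+2\rho)$. The map $f:\widetilde Y\to\B$ is a birational morphism of smooth projective varieties, so $f_*\omega_{\widetilde Y}=\omega_\B=L_{-2\rho}$ in $\cK$. Hence $e(p)=L_\lambda$, and $\chi(e(p))$ is the restriction of $\chi_\lambda$. The result follows from Theorem \ref{general}.
\end{proof}

\begin{remarks}
Let $\widetilde Y$ be an equivariant resolution of any orbit closure, and let $\delta\in X\cap C$. The higher cohomology of $\omega_{\widetilde Y}\otimes f^*L_\delta$ vanishes. So the paths starting at $((Y,0),\delta)$ decompose the $K$-module $H^0(\widetilde Y,\omega_{\widetilde Y}\otimes f^*L_\delta)$. These modules play the part that Demazure modules play in the theory of Lakshmibai-Seshadri paths.
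\end{remarks}

\begin{example}[1]
Let $G=Sl_2$ and $K=SO_2$, and identify $X$ with $\Z$. On the open orbit, $\delta$ decreases from $\lambda+2$ to $0$, and $\eta=\delta-\lambda-2$. At each positive $\delta\in\{\lambda,\lambda-2,\dots\}$ there are two drops, one to each closed orbit. They give the weights $\pm\delta$. The endpoint $\delta=0$ is final exactly when $\lambda$ is even, and it then gives the weight $0$.
\end{example}

\begin{example}[2]
Let $G=Sl_3$ and $K=SO_3$, and write $\delta_i=\delta_{\alpha_i}$ and $\eta_i=\eta_{\alpha_i}$. The orbits are the open orbit, two divisors $Y_1$ and $Y_2$, and a closed orbit.

On the open orbit, $\delta$ moves towards $0$ and $\eta=\delta-\lambda-2\rho$. There is a drop to $Y_i$ when $\eta_i$ is even. By (J2), there is a drop to the closed orbit when $\eta_1+\eta_2$ is odd and $\lfloor\eta_1\rfloor$ is even. On $Y_i$ the coordinate $\delta_i$ is fixed and the other one decreases. There is a drop to the closed orbit whenever that other coordinate passes a positive integer. A path must reach the closed orbit, and it then contributes the representation of dimension $2(\delta_1+\delta_2)-1$.

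For the adjoint representation we start at $(3,3)$. One path drops to the closed orbit at $\delta_1+\delta_2=3$. The only other path makes two drops near $(1,1)$, through whichever $Y_i$ is reached first. This gives $8=5+3$.
\end{example}

\begin{example}[3]
Let $G=Sl_{2n}$ and $K=Sp_{2n}$. The orbits correspond to the perfect matchings of $2n$ points, and $\theta_Y$ sends the $i$th coordinate vector to minus the $j$th when $i$ and $j$ are matched. The codimension of an orbit is $\mathrm{cr}+2\,\mathrm{ne}$, where $\mathrm{cr}$ and $\mathrm{ne}$ count crossing and nested pairs of arcs. There are no real roots. We picture a dominant state as $n$ intervals of integer length on the line, with endpoints $\delta_1>\dots>\delta_{2n}$.

On a wall, two intervals have endpoints congruent modulo $\Z$. Consider re-pairing these four endpoints, from disjoint to crossing or from crossing to nested. This always increases the codimension. It is the only possible drop, and it is a drop exactly when the increase is one. This follows from (J1) by induction. A non-integral move commutes with re-pairing, and $U_\alpha$ keeps a term only if it raises the dimension. An integral descent is itself the re-pairing, and $\alpha$ is compact for any further term.

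The rule therefore reads as follows. Start with the disjoint intervals $[\delta_{2i},\delta_{2i-1}]$, where $\delta_j=\lambda_j+2n+1-2j$. Slide the intervals so that their midpoints shrink proportionally to $0$, with the small displacements of Section \ref{paths}. Re-pair as above when desired, and never let two endpoints meet. Then
\[
\int_{S\in Sp(2n)}s_\lambda(S)\,sp_\mu(S)\,dS
\]
is the number of ways to arrive at concentric intervals of lengths $\mu_i+2(n+1-i)$. Unlike Theorem \ref{littlewood}, this holds for all $\lambda$ with at most $2n$ parts.
\end{example}

\end{document}
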